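\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\esc}{esc}

\title{Sharp tail asymptotics for loop-erased random walk\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
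Let $M_n$ be the length of loop-erased random walk on $\Z^2$ from the center of a ball of radius $n$ to its boundary. We determine the logarithmic asymptotics of both tails of $M_n$. There are constants $a,b\in(0,\infty)$ such that
\begin{align*}
-\log\PP\{M_n\ge\lambda n^{5/4}\}&\sim a\pi^{-5/3}\lambda^{8/3}&&(1\ll\lambda\ll n^{3/4}),\\
-\log\PP\{M_n\le\lambda^{-1}n^{5/4}\}&\sim b\lambda^{4}&&(1\ll\lambda\ll n^{1/4}).
\end{align*}
In more general domains, the first rate depends only on the area and the second only on the distance to the boundary. For lengths of order $n^2$ and $n$ we obtain large deviation rate functions which match these power laws. We also prove an upper bound with exponent $8/3$ that holds in every finite subset of $\Z^2$.
\end{abstract}

\section{Introduction}

Erasing the loops of a random walk in the order in which they appear gives the loop-erased random walk (LERW). By Wilson's algorithm \cite{Wil}, it describes the branches of the uniform spanning tree (UST). On $\Z^2$ it converges to $\mathrm{SLE}_2$ \cite{LSW}, and Lawler and Viklund \cite{LV,LVr} showed that its rescaled length converges to a multiple of the Minkowski content of that curve.

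For $0\in D\subsetneq\Z^2$, let $M_D$ be the number of steps of the LERW from $0$ to $D^c$. Write $M_n$ when $D$ is the ball $B_n$, and let $\widehat M_n$ be the exit time of $B_n$ for the infinite LERW. Kenyon \cite{Ken} found the growth exponent $5/4$, and it follows from Lawler \cite{Law} that $\EE[M_n]\asymp n^{5/4}$. Barlow and Masson \cite{BM} proved that
\begin{equation}\label{BM}
\PP\{M_n>\lambda\EE[M_n]\}\le2e^{-c\lambda},\qquad
\PP\{M_n<\lambda^{-1}\EE[M_n]\}\le C_\alpha e^{-c_\alpha\lambda^{\alpha}}\quad(\alpha<4/5),
\end{equation}
together with versions for other domains. Barlow, Croydon and Kumagai \cite{BCK} raised the second exponent to $4$. For distances in the UST they also gave a lower bound with this exponent and a different constant. Cai, Li, Shiraishi and Xia \cite{CLSX} extended the first bound, still with exponent $1$, to box counts. In the continuum, the corresponding lower tail exponent appears in Holden and Yuan \cite{HY}. Zhan \cite{Zhan} recently found the upper tail exponent for the Minkowski content of chordal and two-sided whole-plane $\mathrm{SLE}_\kappa$, which is $8/3$ when $\kappa=2$. Those results do not give a limiting constant, nor bounds on the lattice that are uniform in $\lambda$ and $n$.

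Our first result needs no assumption on the shape of the domain.

\begin{theorem}\label{T1}
There exist $c>0$ and $C<\infty$ such that, for every finite $D\subset\Z^2$ containing $0$ and every $m\ge0$,
\[
\PP\{M_D\ge m\}\le C\exp\bigl(-c\,m^{8/3}|D|^{-5/3}\bigr).
\]
\end{theorem}

Let $U\subset\mathbb R^2$ be a connected open set of finite area containing $0$. We say that sets $D_n\subset\Z^2$ \emph{approximate} $U$ if $|D_n|/n^2\to\operatorname{area}(U)$ and, for each compact $U'\subset U$, we have $nU'\cap\Z^2\subset D_n$ for large $n$. Below, $m$ depends on $n$, and $f\ll g$ means $f/g\to0$.

\begin{theorem}\label{T2}
There is an absolute constant $a\in(0,\infty)$ such that, if $D_n$ approximate $U$ and $n^{5/4}\ll m\ll n^2$, then
\[
-\log\PP\{M_{D_n}\ge m\}\sim a\,m^{8/3}|D_n|^{-5/3}.
\]
The same holds for $\widehat M_n$, with $D_n=B_n$ on the right.
\end{theorem}

\begin{theorem}\label{T3}
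There is an absolute constant $b\in(0,\infty)$ such that, if $B_n\subset D_n\subsetneq\Z^2$ and $n\ll m\ll n^{5/4}$, then
\[
-\log\PP\{M_{D_n}\le m\}\ge(b+o(1))\,n^5m^{-4}.
\]
Equality holds if $D_n$ is simply connected and $\dist(0,D_n^c)\sim n$. It also holds for $\widehat M_n$, and for the distance in the UST of $\Z^2$ between $0$ and $x_n$, where $|x_n|\sim n$.
\end{theorem}

Since $n\le M_n\le|B_n|$, the only larger deviations are those with $m$ of order $n^2$ or $n$.

\begin{theorem}\label{T4}
\begin{enumerate}
\item There is a convex function $I:(0,1)\to\mathbb R$ such that, whenever $D_n$ approximate some $U$,
\[
-|D_n|^{-1}\log\PP\{M_{D_n}\ge\theta|D_n|\}\to I(\theta).
\]
Moreover, $I(\theta)\sim a\theta^{8/3}$ as $\theta\to0$.
\item There is a nonincreasing function $J:(1,\infty)\to\mathbb R$ such that $-n^{-1}\log\PP\{M_n\le vn\}\to J(v)$ at each continuity point of $J$. Moreover, $J(v)\sim bv^{-4}$ as $v\to\infty$.
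\end{enumerate}
\end{theorem}

\begin{remarks}
1. Let $\Xi$ be the limit in law of the rescaled length in a disk; see (D) in Section \ref{known}. We show that the limits
\begin{equation}\label{constants}
\Lambda=\lim_{K\to\infty}\frac{\log\EE[e^{K^{5/4}\Xi}]}{\pi K^2},\qquad
\Gamma=\lim_{K\to\infty}\frac{-\log\EE[e^{-K^{5/4}\Xi}]}{K}
\end{equation}
exist in $(0,\infty)$, and that $a=\frac38\bigl(\frac5{8\Lambda}\bigr)^{5/3}$ and $b=\frac14\bigl(\frac{4\Gamma}5\bigr)^5$. We do not evaluate these constants.

2. The first bound in \eqref{BM} is proved in \cite{BM} for all simply connected sets of inradius at most $n$, including infinite strips. We use that result as an input. Our improvement of it concerns sets of finite volume.
\end{remarks}

We now outline the proofs. We study $\EE[e^{\pm sM_D}]$, for which the relevant length scale is $r=s^{-4/5}$. Whatever the loop-erasure is, the conditional probability that no erased loop has diameter $r$ or more is at least $e^{-C|D|/r^2}$. On the other hand, each time the walk moves a distance of order $r$, it has a fixed chance of erasing such a loop. A walk without large loops therefore stops quickly, and this gives Theorem \ref{T1}.

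For Theorem \ref{T2}, we compare $\EE[e^{sM_D}]$ from both sides with a power of a partition function on one box of size $Kr$. For one inequality we cut the LERW into strands with well separated ends. For the other we join arbitrary such strands into a single path. The error per box is small compared with $K^2$, \emph{uniformly in $r$}, because the probabilities of escaping from the ends of the strands occur in the same way in both inequalities. This uniformity lets us identify the constant from the scaling limit. Theorem \ref{T3} follows a similar plan, with a chain of balls in place of an array of boxes. Joining paths in neighboring boxes is a familiar device for self-avoiding walk \cite{Mad,DKY}, and Wilson's algorithm is run along a chain of points in \cite{BCK}.

Section \ref{rw} contains notation and estimates on the loop measure. In Section \ref{lerw} we recall what is needed about the LERW and prove Theorem \ref{T1}. Section \ref{cutsec} contains the tools for cutting and joining paths. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{upper}, \ref{lower} and \ref{ends}.

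\section{Notation and background for random walks}\label{rw}

\subsection{Notation}

Under $\PP^x$, $S$ is a simple random walk on $\Z^2$ started at $x$; we omit $x$ when it is $0$. Let $B_R(z)=\{x\in\Z^2:|x-z|\le R\}$ and $B_R=B_R(0)$, and let $\|\cdot\|$ be the maximum norm. We write $|\eta|$ for the number of steps of a path or a family of paths, and $|A|$ for the cardinality of a set. Put
\[
\sigma_D=\min\{t\ge1:S_t\notin D\},\qquad q_D(x,Z)=\PP^x\{S(\sigma_D)\in Z\},
\]
and let $G_D$ be Green's function of $D$. A connected set is simply connected if its complement has no finite component. The constants $c,C$ are positive and absolute unless a dependence is indicated, and may change from line to line.

We freely use the Harnack inequality and the usual estimates for Green's function of a ball and for exiting an annulus \cite[Chapter 6]{LL}. We also use the following standard fact.
\begin{itemize}
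\item[(H)] If $F\subset B_R(z)$ is connected and $\diam F\ge R/100$, then a walk started in $B_R(z)$ hits $F$ before leaving $B_{2R}(z)$ with probability at least $c$.
\end{itemize}
To pass from Laplace transforms to tails we use the one-sided G\"artner--Ellis theorem.
\begin{itemize}
\item[(G)] Suppose that $v_n\to\infty$ and $v_n^{-1}\log\EE[e^{uY_n}]\to g(u)$ for all $u>0$, with $g$ smooth and strictly convex. Then $v_n^{-1}\log\PP\{Y_n\ge g'(1)v_n\}\to g(1)-g'(1)$.
\end{itemize}
The upper bound here is Markov's inequality. For the lower bound, tilt by $e^{uY_n}$, so that $Y_n/v_n\to g'(u)$ in probability, and let $u\downarrow1$.

\subsection{The loop measure}

The loop measure $\mu$ gives mass $4^{-t}/t$ to each rooted loop $\ell$ of length $t\ge1$; see \cite[Chapter 9]{LL}. For finite $D$ define
\[
w_D(A)=4^{-|A\cap D|}\exp\mu\{\ell\subset D:\ell\cap A\ne\varnothing\}.
\]
It is immediate that $w_D(A\cup A')=w_D(A)w_{D\setminus A}(A')$, that $w_D$ is submultiplicative on disjoint sets, and that $w_D(A)$ is increasing in $D\supset A$. If $A_i\subset D_i$ and the $D_i$ are disjoint subsets of $D$, then
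\begin{equation}\label{factor}
1\le\frac{w_D(\bigcup_iA_i)}{\prod_iw_{D_i}(A_i)}
=\exp\mu\{\ell\subset D:\ell\text{ meets }A_i\text{ and }D_i^c\text{ for some }i\}.
\end{equation}

\begin{lemma}\label{loops}
Let $R,L\ge1$.
\begin{enumerate}
\item For finite $V$, $\mu\{\ell\subset V:\diam\ell\ge R\}\le C|V|R^{-2}$.
\item Let $F\subset B_{5L}(z)$ be connected, with $\diam F\ge L/2$. The loops which avoid $F$ and meet both $B_{5L}(z)$ and $B_{20L}(z)^c$ have mass at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Splitting a loop at half its length gives $\PP\{S_t=0,\ \diam S[0,t]\ge R\}\le Ct^{-1}e^{-cR^2/t}$. Divide by $t$ and sum over $t$ and the root to obtain part 1.

For $x,y$ in the outer boundary of $B_{20L}(z)$, let $\mathcal K(x,y)$ be the probability that a walk from $x$ hits $B_{5L}(z)$ and next leaves $B_{20L}(z)$ at $y$, all without hitting $F$. The mass in part 2 is $\sum_{j\ge1}j^{-1}\operatorname{tr}\mathcal K^j$. By (H), the row sums of $\mathcal K$ are at most $1-c$. By Harnack's inequality, $\mathcal K(x,y)\le Cq_{B_{20L}(z)}(z,y)$. Hence $\operatorname{tr}\mathcal K^j\le C(1-c)^{j-1}$.
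\end{proof}

\section{Loop-erased random walks}\label{lerw}

\subsection{Definitions and known results}\label{known}

Let $\LE$ denote chronological loop-erasure and let $\gamma=\LE(S[0,\sigma_D])$, so that $M_D=|\gamma|$. Let $T_R$ be the exit time of $B_R$ for $\gamma$. If $\tau_j$ is the last visit of $S[0,\sigma_D]$ to $\gamma_j$, then $\LE(S[0,\tau_j])=\gamma[0,j]$ and $S(\tau_j+1)=\gamma_{j+1}$. Put $\tau_{-1}=-1$.

If $D$ is finite and $\eta$ is a self-avoiding path from $x\in D$ which ends on first leaving $D$, then $\PP^x\{\gamma=\eta\}=w_D(\eta)$ \cite[Proposition 9.5.1]{LL}. Summing over self-avoiding paths $\xi$ from $x$ to a different point $y\notin D$, with intermediate vertices in $D$, we get
\begin{equation}\label{sumw}
\sum_\xi w_D(\xi)=\begin{cases}q_D(x,y),&x\in D,\\4q_D(x,y),&x\notin D.\end{cases}
\end{equation}
In particular, for a self-avoiding path $\zeta\subset D$ from $x$ to $y$,
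\begin{equation}\label{prefix}
\PP^x\{\gamma\text{ begins with }\zeta\}=4w_D(\zeta)\,q_{D\setminus\zeta}(y,D^c).
\end{equation}

We use the following results, stated with the help of $\EE[M_n]\asymp n^{5/4}$.
\begin{itemize}
\item[(A)] If $D$ is simply connected and all its points are within distance $n$ of $D^c$, then $\PP\{M_D>\lambda n^{5/4}\}\le2e^{-c\lambda}$ \cite[Theorem 1.1]{BM}. If $D=B_n$, $n/4\le|z|\le3n/4$ and $|\arg z|\le\pi/4$, then $\PP\{z\in\gamma\}\ge cn^{-3/4}$ \cite[proof of Proposition 5.7, and Proposition 6.2]{BM}.
\item[(B)] If $B_{4n}\subset D$, the law of $\gamma[0,T_n]$ is comparable, up to absolute constants, to that of the infinite LERW stopped on leaving $B_n$ \cite{Mas}, \cite[Corollary 3.4]{BM}.
\item[(C)] If $B_n\subset D$, then $\PP\{M_D<\lambda^{-1}n^{5/4}\}\le Ce^{-c\lambda^4}$ \cite[Theorem 2.7]{BCK}.
\item[(D)] Let $\DD_n$ be the set of $z\in\Z^2$ such that $z+[-\frac12,\frac12]^2$ lies in the open disk of radius $n$, so that $B_{n-1}\subset\DD_n\subset B_n$. Then $(n^{-5/4}M_{\DD_n},n^{-1}S(\sigma_{\DD_n}))$ converges in law to $(\Xi,\Theta)$. Here $\Xi$ is a constant times the Minkowski content of radial $\mathrm{SLE}_2$ in the unit disk, and $\Theta$ is uniform on the circle and independent of $\Xi$.
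\end{itemize}
In \cite[Theorem 1.1]{LVr}, the convergence in (D) is proved conditionally on any convergent sequence of rescaled exit edges. Our formulation follows by averaging over the exit edge and using the rotation invariance of the limit.

\subsection{The contribution of a short piece of the walk}

For $t\le t'$ let $H[t,t']=\max_{t\le v\le t'}|\LE(S[v,t'])|$. If $t'\le\sigma_D$ and $\tau_j,\dots,\tau_k\in[t,t')$, then $\LE(S[\tau_j,t'])$ begins with $\gamma[j,k+1]$. Therefore
\begin{equation}\label{subadd}
\#\{j:t\le\tau_j<t'\}\le H[t,t'],\qquad M_D\le|\LE(S[0,t])|+H[t,\sigma_D].
\end{equation}

\begin{lemma}\label{height}
If $R\ge1$ and $0\in V\subset B_R$, then $\PP\{H[0,\sigma_V]>\lambda R^{5/4}\}\le Ce^{-c\lambda}$ for all $\lambda\ge0$.
\end{lemma}

\begin{proof}
We may assume that $V$ is connected. Collapse $V^c$ to a vertex $\partial$, and let the walk jump from $\partial$ to $0$. Run this chain in stationarity during $(-\infty,0]$ and condition it to be at $\partial$ at time $0$. By the Markov chain tree theorem \cite[Chapter 4]{LP}, the edges by which it last left the vertices of $V$ form a wired UST of $V$. Its last passage from $\partial$ to $\partial$, without the initial jump, has the law of $S[0,\sigma_V]$. The loop-erasure of each terminal segment of this passage is a branch of the tree. Thus $H[0,\sigma_V]$ is stochastically dominated by the height of the wired UST of $V$.

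This height is at most one more than the length of the longest tree path with all vertices in $V$, which is an increasing function of the edges. By the Feder--Mihail inequality \cite[Chapter 4]{LP}, identifying vertices stochastically decreases the UST. It is therefore enough to bound the height of the wired UST of the square $W=[-R,R]^2\cap\Z^2$.

Choose $k$ with $R<2^k\le2R$. Let $\mathcal T_{k+1}=W^c$, and let $\mathcal T_j$ be the union of $W^c$ and the branches from $W\cap2^j\Z^2$, for $0\le j\le k$. Each component of $\Z^2\setminus\mathcal T_{j+1}$ is simply connected and has inradius at most $C2^j$. By Wilson's algorithm and (A), the probability that some point of $W\cap2^j\Z^2$ has tree distance more than $\lambda2^{k-j}2^{5j/4}$ from $\mathcal T_{j+1}$ is at most $C4^{k-j}\exp(-c\lambda2^{k-j})$. For $\lambda\ge1$, these probabilities sum to at most $Ce^{-c\lambda}$, and the distances sum to at most $C\lambda R^{5/4}$.
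\end{proof}

\begin{cor}\label{finish}
Let $R\ge1$ and $x\in D$. If $B_R(x)$ meets a component of $D^c$ of diameter at least $R$, then $\PP^x\{H[0,\sigma_D]\le CR^{5/4}\}\ge c$.
\end{cor}

\begin{proof}
By (H), the walk leaves $D$ before it leaves $B_{4R}(x)$ with probability at least $c$. Apply Lemma \ref{height} to $D\cap B_{4R}(x)$, with $\lambda$ a large constant.
\end{proof}

\subsection{Walks without large loops}

In this subsection $D$ is finite and contains $0$. The path $S[\tau_{j-1}+1,\tau_j]$ is a loop at $\gamma_j$. Cutting it at its visits to $\gamma_j$ gives what we call \emph{elementary loops}. Each cycle removed during the loop-erasure lies within one elementary loop.

For $V\subset D$ and $R\ge1$, call a loop \emph{large} if it has diameter at least $R$ and comes within distance $20R$ of $V$. Let $\mu(V,R)$ be the mass of the large loops in $D$, and let $\cN=\cN(V,R)$ be the event that no elementary loop is large.

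\begin{lemma}\label{small}
We have $\PP(\cN\mid\gamma)\ge e^{-\mu(V,R)}$.
\end{lemma}

\begin{proof}
Let $f_j$ be the probability that a walk from $\gamma_j$ returns to $\gamma_j$ within $D\setminus\gamma[0,j-1]$. Let $g_j$ be the probability that it does so along a loop which is not large. Summing over the possible elementary loops gives
\[
-\log\PP(\cN\mid\gamma)=\sum_{j<M_D}\log\frac{1-g_j}{1-f_j}=\sum_{j<M_D}\sum_{k\ge1}\frac{f_j^k-g_j^k}k.
\]
The $(j,k)$ term is the mass of a set of large loops in $D$ which avoid $\gamma[0,j-1]$ and visit $\gamma_j$ exactly $k$ times. These sets are disjoint.
\end{proof}

\begin{prop}\label{moment}
There exists $c_0>0$ such that, for all $V\subset D$ and $R\ge1$,
\[
\EE\bigl[\exp(c_0R^{-5/4}|\gamma\cap V|)\bigr]\le Ce^{\mu(V,R)}.
\]
\end{prop}

\begin{proof}
Divide the walk into rounds. A round starts at the first visit to $V$ which is before $\sigma_D$ and not earlier than the end of the previous round. If it starts at $x$, it ends on leaving $D\cap B_{20R}(x)$. By \eqref{subadd}, $|\gamma\cap V|\le\sum_iH_i$, where $H_i$ is the value of $H$ on the $i$th round.

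Take coordinates centered at $x$. Say that the round makes a \emph{cross} if the walk, before leaving $B_{20R}(x)$ and disregarding $D$, first goes from $\{z_1\le-5R\}$ to $\{z_1\ge5R\}$ within $\{|z_2|\le R\}$, and later does the same with the coordinates exchanged. Given the past, this has probability at least some absolute $p>0$.

We claim that on $\cN$ only the last round can make a cross. Otherwise a cross is completed before $\sigma_D$. At each time $t\in(\tau_{j-1},\tau_j]$ during the cross we have $|S_t-\gamma_j|<R$. The two corresponding subpaths of $\gamma$ then traverse $[-2R,2R]^2$ horizontally and vertically, so they share a vertex of this square. But $\gamma$ is self-avoiding, so they can share only the last vertex of the first subpath, and that vertex has $z_1>4R$. This proves the claim.

By Lemma \ref{height}, we can choose $c_0$ so that $\exp(c_0R^{-5/4}H_i)$ has conditional mean at most $1+p/2$. Its conditional mean restricted to the event of no cross is then at most $1-p/2$. Summing over the number of rounds,
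\[
\EE\bigl[\exp(c_0R^{-5/4}|\gamma\cap V|);\cN\bigr]\le1+(1+p/2)\sum_{i\ge0}(1-p/2)^i.
\]
Lemma \ref{small} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Taking $V=D$ and using Lemma \ref{loops} gives
\begin{equation}\label{apriori}
\EE[e^{sM_D}]\le C\exp(C|D|s^{8/5}),\qquad0<s\le c_0.
\end{equation}
We may assume that $0<m\le|D|$. Apply Markov's inequality with $s=c(m/|D|)^{5/3}$ and $c$ small.
\end{proof}

The same method controls the regularity of $\gamma$. Call $\gamma_j\in D$ a \emph{$(\delta,r)$-return} if there is $i<j$ with $|\gamma_i-\gamma_j|\le\delta$ and $\gamma[i,j]\not\subset B_r(\gamma_j)$. These are the endpoints of quasi-loops in the sense of Schramm \cite{Sch}.

\begin{prop}\label{regular}
Let $1\le\delta\le r/50$ and $k\ge1$. Each of the following fails with probability at most $C\exp(C|D|r^{-2}-ck)$.
\begin{enumerate}
\item The path $\gamma$ is a concatenation of at most $k$ subpaths of diameter at most $r$.
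\item The $(\delta,r)$-returns can be covered by at most $k$ balls of radius $6\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $V=D$ and $R=r/50$. By Lemmas \ref{loops} and \ref{small}, it suffices to show that failure and $\cN$ occur together with probability at most $Ce^{-ck}$.

In the preceding proof, the probability that $\cN$ holds and there are more than $k$ rounds is at most $C(1-p)^k$. On $\cN$, each round corresponds to a subpath of $\gamma$ of diameter at most $42R+2\le r$. This proves part 1.

For part 2, call $t<\sigma_D$ \emph{risky} if $\LE(S[0,t])$ visits $B_\delta(S_t)$ and afterwards leaves $B_r(S_t)$. This depends only on $S[0,t]$, and $\tau_j$ is risky whenever $\gamma_j$ is a return. Now let each round start at the next risky time $t$ and end on leaving $D\cap B_{6\delta}(S_t)$. These balls cover the returns. At a risky time, $\LE(S[0,t])$ has a subpath $F\subset B_{3\delta}(S_t)$ of diameter at least $\delta$ which precedes a vertex outside $B_r(S_t)$. By (H), with conditional probability at least $c$ the walk hits $F$ before leaving $B_{6\delta}(S_t)$. It then either leaves $D$ or erases a cycle of diameter at least $r-6\delta\ge R$. Thus each round, with conditional probability at least $c$, is the last one or violates $\cN$.
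\end{proof}

\section{Estimates for cutting and joining paths}\label{cutsec}

Fix $\rho\ge100$. For $x\in A\subset\Z^2$, put $O=B_\rho(x)\setminus A$ and
\[
p_x(v)=q_O(x,v)\mathbf 1\{v\notin A\},\qquad\esc_A(x)=\sum_vp_x(v).
\]
Thus $\esc_A(x)$ is the probability that a walk from $x$ leaves $B_\rho(x)$ without returning to $A$. Part 2 of the next lemma is a version, for arbitrary directions, of an estimate of Masson \cite{Mas}; see \cite[Proposition 2.3]{BM}.

\begin{lemma}\label{tip}
\begin{enumerate}
\item We have $\rho^2\esc_A(x)\le1+\sum_{u\in O}q_O(u,x)$.
\item Let $\nu$ be a unit vector with $(z-x)\cdot\nu\le0$ for all $z\in A\cap B_{\rho+1}(x)$. Then $p_x$ gives mass at least $\esc_A(x)/32$ to $\{v:(v-x)\cdot\nu\ge\rho/16\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Optional stopping gives $\rho^2\esc_A(x)\le\EE^x|S(\sigma_O)-x|^2=\EE^x[\sigma_O]$. By path reversal, the expected number of visits to $u\in O$ before $\sigma_O$ is $q_O(u,x)$. This proves part 1.

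Let $Y=(S(\sigma_O)-x)\cdot\nu$. Then $\EE^x[Y]=0$, $\EE^x[Y^2]=\EE^x[\sigma_O]/2$ and $|Y|\le2\rho$. Also, $Y>0$ implies $S(\sigma_O)\notin A$. Hence
\[
\frac\rho8\esc_A(x)\le\frac{\EE^x[Y^2]}{4\rho}\le\EE^x[Y^+]\le\frac\rho{16}\esc_A(x)+2\rho\,\PP^x\{Y\ge\rho/16\}.\qedhere
\]
\end{proof}

We call the endpoints of a family of paths its \emph{tips}.

\begin{lemma}[Cutting]\label{cut}
Let $V$ be finite, $Z\subset V^c$, $h=q_V(\cdot,Z)$, and let $o\in V$ satisfy $h(o)>0$. Let $\eta_1,\dots,\eta_k$ be disjoint self-avoiding paths in $V$, with union $A$. Suppose that their $2k$ tips are more than $10\rho$ away from each other, from $o$ and from $V^c$. Let $\Phi$ be the union of the balls of radius $4\rho$ about the tips. Run a walk from $o$, conditioned to leave $V$ in $Z$. The probability that its loop-erasure contains all the $\eta_i$ as subpaths, in any order and with any orientations, is at most
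\[
C^k\,\frac{\max_\Phi h}{\min_\Phi h}\;w_V(A)\prod_{x\ \mathrm{tip}}\esc_A(x).
\]
\end{lemma}

\begin{proof}
Write $q=q_{V\setminus A}$ and $G=G_{V\setminus A}$. A path containing the $\eta_i$ consists of these paths and $k+1$ connecting paths. By submultiplicativity of $w_{V\setminus A}$ and \eqref{sumw}, the probability is at most
\begin{equation}\label{orders}
\frac{4^kw_V(A)}{h(o)}\sum q(o,y_1)q(x_1,y_2)\cdots q(x_{k-1},y_k)q(x_k,Z).
\end{equation}
The sum is over orders and orientations, and the $i$th path traversed runs from $y_i$ to $x_i$. We may assume that all the escape probabilities are positive, since otherwise the sum vanishes.

Fix a tip $y$ and a point $u\notin A$ with $2\rho-1<|u-y|\le2\rho$. Let $G^*$ be the maximum of $G(v,u)$ over $|v-u|\ge\rho/2$. By the maximum principle it is attained at some $v\in B_{3\rho}(y)$. Stopping the walk on leaving $B_{6\rho}(y)$ and using (H), we get $G^*\le C+(1-c)G^*$. So $G^*\le C$, and path reversal gives
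\[
q(u,y)=\sum_vp_y(v)G(v,u)\le C\esc_A(y).
\]
Also $q(u,B_{4\rho}(y))\ge c$, by (H). The strong Markov property on entering $B_{2\rho}(y)$ now yields
\[
q(z,y)\le C\esc_A(y)\,q(z,B_{4\rho}(y)),\qquad z\notin B_{4\rho}(y).
\]
The balls $B_{4\rho}(y)$ are disjoint, and a walk from $o$ hits $\Phi$ before leaving $V$ with probability at most $h(o)/\min_\Phi h$. Therefore, for every tip $x$,
\[
\sum_y\frac{q(o,y)}{\esc_A(y)}\le\frac{Ch(o)}{\min_\Phi h},\qquad
\sum_{y\ne x}\frac{q(x,y)}{\esc_A(x)\esc_A(y)}\le C,\qquad
\frac{q(x,Z)}{\esc_A(x)}\le\max_\Phi h,
\]
where $y$ ranges over the tips. Take the factor $\prod_x\esc_A(x)$ out of \eqref{orders} and sum over $y_k,\dots,y_1$ in turn.
\end{proof}

To join paths cheaply we must avoid deeply nested connections. Suppose that $2k$ points on a circle are divided into blocks, each consisting of an even number of consecutive points. In each block, join the first and last points by a \emph{long arc}, and pair off the other points consecutively by \emph{short arcs}.

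\begin{lemma}\label{match}
For every perfect matching of the $2k$ points, the blocks can be chosen so that the matching and the arcs together form a single cycle.
\end{lemma}

\begin{proof}
Start with blocks of size two, so that every cycle contains a long arc. If there are several cycles, then two neighboring blocks have long arcs $\{x,y\}$ and $\{x',y'\}$ on different cycles, with $x'$ following $y$. Merging these blocks replaces the two arcs by the long arc $\{x,y'\}$ and the short arc $\{y,x'\}$. This merges the two cycles, and every cycle still contains a long arc. Repeat.
\end{proof}

\section{The upper tail of $M_D$ and $\widehat M_n$}\label{upper}

Let $D_n$ approximate $U$. We treat two cases together: either $D=D_n$, or $D_n=B_n$ and $D=B_{4n}$. Let $\gamma$ be the LERW in $D$ and let $Y$ be its exit time from $D_n$. In the first case $Y=M_{D_n}$. In the second, the law of $Y$ is comparable to that of $\widehat M_n$, by (B). From now on $s=r^{-5/4}$.

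\begin{prop}\label{laplace}
The limit $\Lambda$ in \eqref{constants} exists in $(0,\infty)$, and
\[
\log\EE[e^{sY}]\sim\Lambda|D_n|s^{8/5}\qquad\text{as }r\to\infty\text{ and }n/r\to\infty.
\]
\end{prop}

\subsection{The partition function of a box}

We choose $\eps$ small, then $K$ large depending on $\eps$, and finally $r$ and $n/r$ large depending on $\eps$, $K$ and the sequence $(D_n)$. Put
\[
L=\lceil Kr\rceil,\qquad\delta=\lceil LK^{-10}\rceil,\qquad\rho=LK^{-11}.
\]
A \emph{box} is a lattice translate of $Q=[-L,L)^2\cap\Z^2$, and in each box we use coordinates relative to its center. Let $Q^-=\{z:\|z\|\le(1-3\eps)L\}$. A \emph{level} is a multiple $t$ of $\delta$ in $[(1-2\eps)L,(1-\eps)L]$. The number of levels is between $\eps K^{10}/2$ and $K^{10}$.

\begin{defin}
A \emph{$t$-strand} is an unoriented self-avoiding path which meets $Q^-$, has both endpoints in $\{\|z\|=t\}$, and has all other vertices in $\{\|z\|<t\}$. A \emph{system} $\eta$ is a level $t$ together with a possibly empty set of at most $K^{9/8}$ disjoint $t$-strands, whose tips are more than $\delta$ apart. Define
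\[
\cZ=\sum_{\text{systems }\eta}w_Q(\eta)\,e^{s|\eta|}\prod_{x\ \mathrm{tip}}\esc_\eta(x).
\]
\end{defin}

Note that $\cZ\ge1$ and that $\cZ$ depends only on $\eps$, $K$ and $r$.

Fix finitely many disjoint closed axis-parallel squares in $U\setminus\{0\}$ which cover all but a fraction $\eps$ of its area. In the dilation by $n$ of each square, place a largest possible square array of boxes with an odd number of rows. All these boxes lie in $D_n\setminus\{0\}$. Their number $N$ satisfies
\begin{equation}\label{count}
4L^2N=(1+O(\eps))|D_n|,\qquad|D|\le CL^2N.
\end{equation}

By some fixed rule, divide $\gamma$ into as few subpaths of diameter at most $r$ as possible, and call them \emph{pieces}. Likewise cover its $(\delta,LK^{-3})$-returns by as few balls of radius $6\delta$ as possible. A box is \emph{good} if it meets at most $K^{2.1}$ pieces and at most $K^8$ of these balls.

\begin{lemma}\label{level}
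If $Q\subset D\setminus\{0\}$ is good, then for some level $t$ the $t$-strands contained in $\gamma$ form a system $\eta$, and $|\gamma\cap Q^-|\le|\eta|$.
\end{lemma}

\begin{proof}
Consider the subpaths of $\gamma$ between consecutive visits to $Q^-$. Call the maximum of $\|z\|$ on such a subpath its \emph{reach}, and call the subpath \emph{tall} if its reach is at least $(1-2\eps)L$. Since $\eps L>r$, no two tall subpaths start in the same piece. So there are at most $K^{2.1}$ of them. Discard a level $t$ in each of the following cases.
\begin{enumerate}
\item The set $\{\|z\|=t\}$ meets one of the balls. This removes at most $CK^8$ levels.
\item The set $\{\|z\|=t\}$ meets more than $K^{9/8}$ pieces. Each piece meets at most $CK^9$ such sets, so this removes at most $CK^{9+2.1-9/8}=CK^{9.975}$ levels.
\item The level $t$ is within $LK^{-3}$ of the reach of a tall subpath. This removes at most $CK^{7+2.1}$ levels.
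\end{enumerate}
For large $K$ some level $t$ remains. As $\gamma$ starts and ends outside $Q$, each of its vertices in $Q^-$ is an intermediate vertex of a $t$-strand. No two $t$-strands start in the same piece, so there are at most $K^{9/8}$ of them.

Let $\gamma_i,\gamma_j$, with $i\le j$, be two of their tips. If $\gamma[i,j]$ meets $Q^-$, then it leaves $B_{LK^{-3}}(\gamma_j)$. If not, then $\gamma_i$ and $\gamma_j$ are the first and last points of norm $t$ on a tall subpath. Its reach exceeds $t+LK^{-3}$, so again $\gamma[i,j]$ leaves that ball. Since $\gamma_j$ is not a return, $|\gamma_i-\gamma_j|>\delta$.
\end{proof}

\subsection{Comparison with the partition function}

\begin{lemma}\label{up}
We have $\log\EE[e^{sY}]\le N(\log\cZ+2\eps^{1/2}K^2)$.
\end{lemma}

\begin{proof}
Let $\mathcal E_1$ be the event that there are at most $K^{2.05}N$ pieces and at most $K^7N$ balls. By Proposition \ref{regular} and \eqref{count}, $\PP(\mathcal E_1^c)\le\exp(-cK^{2.05}N)$. Each piece or ball meets at most four boxes, so on $\mathcal E_1$ all but $\eps N$ boxes are good.

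Given a family of at least $(1-\eps)N$ boxes, let $V$ be what remains of $D_n$ after their sets $Q^-$ are removed. Let $\mathcal E_2$ be the event that $s|\gamma\cap V|\le\eps^{1/2}K^2N$ for every such family. At most $C\eps L^2N$ points of $D$ lie within distance $21r$ of $V$. Take $R=\eps^{1/2}r$, and apply Lemma \ref{loops} separately to loops of diameter less than $r$ and at least $r$. This gives
\[
\mu(V,R)\le C\eps L^2NR^{-2}+CL^2Nr^{-2}\le CK^2N.
\]
Proposition \ref{moment} now yields $\PP(\mathcal E_2^c)\le C2^N\exp((C-c_0\eps^{-1/8})K^2N)$. By \eqref{apriori}, $\EE[e^{2sY}]\le\exp(CK^2N)$. So, by the Cauchy--Schwarz inequality, $(\mathcal E_1\cap\mathcal E_2)^c$ contributes at most $1$ to $\EE[e^{sY}]$.

On $\mathcal E_1\cap\mathcal E_2$, let $\eta_Q$ be the system of Lemma \ref{level} if $Q$ is good, and an empty system otherwise. Then
\[
sY\le s|\gamma\cap D_n|\le\eps^{1/2}K^2N+s\sum_Q|\eta_Q|.
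\]
Sum over all choices of $(\eta_Q)$, using Lemma \ref{cut} with $h\equiv1$. A loop which meets $\eta_Q$ and $Q^c$ has diameter at least $\eps L$, so the ratio in \eqref{factor} is at most $\exp(C\eps^{-2}N)$. We obtain
\[
\EE[e^{sY}]\le1+\exp\bigl((\eps^{1/2}K^2+CK^{9/8}+C\eps^{-2})N\bigr)\cZ^N.\qedhere
\]
\end{proof}

\begin{lemma}[Joining]\label{join}
We have $\log\EE[e^{sY}]\ge N(\log\cZ-C_\eps K^{9/8}\log K)$.
\end{lemma}

\begin{proof}
Choose a system $\eta_Q$, of level $t_Q$, in every box, and let $A$ be the union of all the strands. We first draw curves which join the strands into one path. We then replace the curves by lattice paths.

\emph{Step 1: ordering the boxes.} Traverse each array row by row, in alternating directions, from one corner to the opposite one. Give each box an entry point and an exit point, at the midpoints of two different sides. Do this so that the exit point of a box is the entry point of the next, and so that the first and last of these points lie on the boundary of the array.

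Since $U$ is connected, there are disjoint simple polygonal arcs in $U$ joining $0$ to the first of our squares, and each square to the next. They can be chosen to meet the squares only at the corners just used. Add a further disjoint arc from the last square to infinity, and stop it at a large distance $C_1$ from $0$. Dilate these arcs by $n$ and attach them to the first entry point and last exit point of each array. Their total length is $O(n)$.

\emph{Step 2: curves inside a box.} Let the system have level $t$ and be nonempty, and put $h_0=\eps L/10$. Parametrize the curve $\{\theta\in\mathbb R^2:\|\theta\|=t\}$ by arc length, and give the point $(1+h/t)\theta$ the coordinates $(\theta,h)$, for $0\le h\le3h_0$. These coordinates are bi-Lipschitz with absolute constants.

Apply Lemma \ref{match} to the tips, matched by the strands. Each arc spans an interval $\Delta$ of values of $\theta$. Let $f_\Delta(\theta)=h_0\wedge\dist(\theta,\Delta^c)$. Draw a short arc as the graph of $f_\Delta$ over $\Delta$, and a long arc as the graph of $2f_\Delta$. Delete one long arc. From its ends $\theta_1,\theta_2$ draw the rays $(\theta_i\pm h/4,h)$, $0\le h\le3h_0$, leaning away from the shorter interval between $\theta_1$ and $\theta_2$.

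Points $(\theta,h)$ and $(\theta',h')$ on different curves are at distance at least $c(h\vee h')$. Indeed:
\begin{itemize}
\item for graphs over disjoint intervals, and for the two rays, $|\theta-\theta'|\ge(h+h')/4$;
\item if $(\theta,h)$ is on a long arc and $(\theta',h')$ is on a short arc below it, or if $(\theta,h)$ is on a ray and $(\theta',h')$ is on a graph, then $h'\le h/2+2|\theta-\theta'|$.
\end{itemize}
Moreover, each curve stays at distance at least $c\delta$ from all tips other than its own.

The tops of the rays are at least $ch_0$ apart. Connect one to the entry point and the other to the exit point, within the frame $\{t+3h_0\le\|z\|\le L\}$. Use two curves of length at most $CL$ which keep distance $c_\eps L$ from each other and, except for a final perpendicular segment, from the boundary of the box. If the system is empty, connect the entry and exit points to each other within the frame.

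The strands and curves now form one path from $0$ which traverses every strand. Call its portions before, between and after the strands \emph{links}.

\emph{Step 3: tubes.} Let $d(z)$ be the minimum of $h_0$ and the distance from $z$ to the filled squares $\{\|\cdot\|\le t_Q\}$. The \emph{tube} of a link is the union of the balls $B_{C\rho}(x)$ about its tips and the balls $B_{c_\eps d(z)}(z)$ about its points $z$ with $d(z)\ge\rho$. To the last tube we add the complement of $B_{C_1n/2}$. Recall that $\rho\le\delta/K$. For small $c_\eps$ and large $K$, Step 2 shows that the tubes are disjoint and avoid every $Q^-$. All but the last lie in $D_n$.

Each link can be followed inside its tube by a Harnack chain of balls of radius comparable to $c_\eps d(z)$. A curve of Step 2 needs at most $C_\eps\log K$ balls, because $d$ grows linearly along it from $\rho$ until it is of order $h_0$ or the curve turns back. The arcs of Step 1 need $O(n/L)=o(N)$ balls. So the total number of balls is at most $C_\eps NK^{9/8}\log K$.

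Consider a link from a tip $x$ to a tip $y$ whose chain has $k$ balls. Let $O$ be the intersection of its tube with $D\setminus A$. Decomposing at the first exit from $B_\rho(x)$ and the last visit to $B_\rho(y)^c$ gives
\begin{equation}\label{link}
q_O(x,y)=\sum_{u,v}p_x(u)G_O(u,v)p_y(v)\ge c^k\esc_A(x)\esc_A(y).
\end{equation}
To see the inequality, apply Lemma \ref{tip}(2) with the outward normals of the squares. This lets us restrict to $u,v$ at distance at least $\rho/16$ from the squares. A walk from such a $u$ follows the chain and enters $B_{\rho/64}(v)$ with probability at least $c^k$, and $G_O(\cdot,v)\ge c$ on that ball.

In the same way, $q_O(0,y)\ge c^k\esc_A(y)$ for the first link and $q_O(x,D^c)\ge c^k\esc_A(x)$ for the last. For the latter, note that $\PP^z\{S_j\in D\}\le C|D|/j$ and $|D|=O(n^2)$. Hence, if $C_1$ is large, a walk started at distance $C_1n$ visits $D^c$ before $B_{C_1n/2}$ with probability at least $1/2$.

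\emph{Step 4: summation.} Replace the $i$th link by any self-avoiding path $\xi_i$ through its set $O_i$ with the same ends, except that the last one ends in $D^c$. The result is a self-avoiding path from $0$ to $D^c$ with $Y\ge\sum_Q|\eta_Q|$. By \eqref{factor}, its probability is
\[
w_D(A)\,w_{D\setminus A}\Bigl(\bigcup_i\xi_i\Bigr)\ge\prod_Qw_Q(\eta_Q)\prod_iw_{O_i}(\xi_i).
\]
The $\xi_i$ avoid $Q^-$, so $\eta_Q$ is exactly the set of $t_Q$-strands of this path. The path and the levels therefore determine all our choices, and each path arises at most $K^{10N}$ times. Sum over the $\xi_i$ using \eqref{sumw} and Step 3, and then over the systems.
\end{proof}

\begin{proof}[Proof of Proposition \ref{laplace}]
Lemma \ref{join} and \eqref{apriori} give $0\le\log\cZ\le CK^2$. Let $\psi=r^2|D_n|^{-1}\log\EE[e^{sY}]$. By Lemmas \ref{up} and \ref{join} and \eqref{count},
\begin{equation}\label{psi}
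\Bigl|\psi-\frac{\log\cZ}{4K^2}\Bigr|\le C\eps^{1/2}
\end{equation}
whenever $r$ and $n/r$ are large enough. Apply this also to the disks $\DD_{\lceil ur\rceil}$, with $u$ large and fixed and with the same $\cZ$. For these disks, (D) and the uniform integrability given by Theorem \ref{T1} show that
\[
\psi\to\Psi(u):=(\pi u^2)^{-1}\log\EE[e^{u^{5/4}\Xi}]\qquad\text{as }r\to\infty.
\]
Thus, for every large $u$, all limit points of $(4K^2)^{-1}\log\cZ$ as $r\to\infty$ are within $C\eps^{1/2}$ of $\Psi(u)$. As $\eps$ is arbitrary, $\Psi(u)$ has a finite limit $\Lambda$, and \eqref{psi} gives $\psi\to\Lambda$ in general.

It remains to show that $\Lambda>0$. Consider the LERW in $B_{100L}$ and the single box $Q$ centered at $(50L,0)$. By (A) and Jensen's inequality, $\EE[e^{s|\gamma\cap Q^-|}]\ge\exp(cK^{5/4})$. By Proposition \ref{regular}, $Q$ fails to be good with probability at most $\exp(-cK^{2.1})$. By \eqref{apriori} and Cauchy--Schwarz, that event contributes at most $1$ to the expectation. Lemmas \ref{level} and \ref{cut} and \eqref{factor} then give
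\[
\exp(cK^{5/4})\le1+\exp(CK^{9/8}+C\eps^{-2})\,\cZ.
\]
Since $5/4>9/8$, Lemma \ref{join} with one sufficiently large $K$ gives $\Lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $s=(5m/(8\Lambda|D_n|))^{5/3}$. The assumptions on $m$ say exactly that $r\to\infty$ and $n/r\to\infty$. By Proposition \ref{laplace}, (G) applies to $sY$ with $v_n=\Lambda|D_n|s^{8/5}=5sm/8$ and $g(u)=u^{8/5}$. Hence $-\log\PP\{Y\ge m\}\sim3sm/8=a\,m^{8/3}|D_n|^{-5/3}$.
\end{proof}

\section{The lower tail of $M_D$ and $\widehat M_n$}\label{lower}

Let $\phi(K)=-\log\EE[\exp(-K^{5/4}\Xi)]$. This function is increasing. By (C), $\PP\{\Xi<K^{-1/4}\}\le Ce^{-cK}$. Together with Jensen's inequality, this gives
\begin{equation}\label{phi}
cK\le\phi(K)\le CK^{5/4}\qquad\text{for large }K.
\end{equation}
Throughout this section $K$ is large, $r$ is large depending on $K$, and $s=r^{-5/4}$. In the two propositions below we may assume that $D$ is finite, by intersecting it with a large square and using recurrence.

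\begin{prop}\label{lowlow}
Suppose that every component of $D^c$ has diameter at least $3r$, and let $d=\dist(0,D^c)$. Then
\[
-\log\EE[e^{-sM_D}]\le\Bigl(1+\frac d{Kr-2}\Bigr)\bigl(\phi(K)+\log(CK)\bigr).
\]
\end{prop}

\begin{proof}
We first show that $\EE[e^{-sM_D}]\ge cK^{-1}e^{-\phi(K)}$ if $d\le Kr$. For $d\le3r$ this follows from Corollary \ref{finish}. Otherwise take $z\in D^c$ with $|z|=d$, and let $l=\lfloor d\rfloor-2$. Then
\[
\EE\bigl[e^{-sM_{\DD_l}};\ |S(\sigma_{\DD_l})-z|\le3r\bigr]\ge cK^{-1}e^{-\phi(K)}
\]
for large $r$, uniformly in $z$. Indeed, along any sequence with $z/r\to z_*$, (D) shows that the left side has a limit which is at least $c|z_*|^{-1}e^{-\phi(|z_*|)}$, and $3\le|z_*|\le K$. Now apply \eqref{subadd} and Corollary \ref{finish} at time $\sigma_{\DD_l}$.

In general, choose lattice points $z_0\in D^c,z_1,\dots,z_k=0$ with $|z_i-z_{i-1}|\le Kr$ and $k\le1+d/(Kr-2)$. Run Wilson's algorithm, rooted at $D^c$, from $z_1,\dots,z_k$ in this order. At the $i$th step $z_{i-1}$ is already in the tree, so the first part of the proof applies conditionally to the new branch, which may be empty. The length of the path from $0$ to $D^c$ is at most the sum of the lengths of these branches.
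\end{proof}

For the opposite bound put
\[
L=\lceil Kr\rceil,\qquad R=K^{2/3}r,\qquad\rho=r.
\]
For $z\in\Z^2$ and $W\subset\Z^2$, let $\mathcal P(z,W)$ be the set of self-avoiding paths which start in $W\cap B_r(z)$, never return to $W$, and end on first leaving $B_{L-R}(z)$.

\begin{lemma}\label{onestep}
Write $x,y$ for the first and last vertices of $\eta$. For all $z$ and $W$,
\[
\Sigma:=\sum_{\eta\in\mathcal P(z,W)}w_{B_{L-R/2}(z)}(\eta)\esc_\eta(x)\esc_\eta(y)\,e^{-s|\eta|}\le\exp\bigl(CK^{5/6}-\phi(K)\bigr).
\]
\end{lemma}

\begin{proof}
Let $O=B_r(x)\setminus\eta$. By Lemma \ref{tip}(1) and \eqref{sumw}, $\esc_\eta(x)\le r^{-2}\sum_\xi w_O(\xi)$. Here $\xi$ ranges over the self-avoiding paths which end at $x$ and otherwise lie in $O$, including the trivial path. Let $u\in B_{2r}(z)$ be the first vertex of $\xi$, let $\zeta$ be $\xi$ followed by $\eta$, and let $D'=u+\DD_L$. Since $B_{L-R/2}(z)\subset D'$,
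\[
w_{B_{L-R/2}(z)}(\eta)\,w_O(\xi)\le w_{D'}(\zeta).
\]

The path $\zeta$ lies in $B_{|y-z|}(z)$. Apply Lemma \ref{tip}(2) at $y$ in the direction of $y-z$, and then the estimate for exiting an annulus. This gives $q_{D'\setminus\zeta}(y,(D')^c)\ge cK^{-1}\esc_\eta(y)$. By \eqref{prefix}, $w_{D'}(\zeta)\esc_\eta(y)$ is therefore at most $CK$ times the probability that the LERW from $u$ in $D'$ begins with $\zeta$.

For fixed $u$ these events are disjoint. Also, $\zeta$ determines $(\xi,\eta)$, because $x$ is its last vertex in $W$. Finally, $\xi\subset B_{2r}(u)$ and $|y-u|>L-2R$. Summing over the $O(r^2)$ points $u$, we get
\[
\Sigma\le CK\,\EE\bigl[e^{-s(T_{L-2R}-T_{2r})}\bigr]
\le CK\Bigl(e^{K^{1/2}}\EE[e^{-sT_{L-2R}}]+\PP\{sT_{2r}>K^{1/2}\}\Bigr),
\]
where the exit times refer to the LERW in $\DD_L$. By (B) and Theorem \ref{T1}, the last probability is at most $C\exp(-cK^{4/3})$. By \eqref{phi}, this is at most $e^{-\phi(K)}$.

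If $T_{L-2R}\le m$, then there is a time $t<\sigma_{\DD_L}$ with $|\LE(S[0,t])|\le m$ and $|S_t|>L-2R$. The first such time is a stopping time. Applying \eqref{subadd} and Corollary \ref{finish} there, we find
\[
\PP\{T_{L-2R}\le m\}\le C\,\PP\{M_{\DD_L}\le m+CR^{5/4}\}\qquad\text{for all }m.
\]
Since $sR^{5/4}=K^{5/6}$, it follows that $\EE[e^{-sT_{L-2R}}]\le Ce^{CK^{5/6}}\EE[e^{-sM_{\DD_L}}]$. By (D), the last expectation is at most $2e^{-\phi(K)}$ for large $r$.
\end{proof}

\begin{prop}\label{lowup}
Let $n\ge10L$, $B_n\subset D\subsetneq\Z^2$ and $k=\lfloor(n-5L)/(L+r)\rfloor$. Then
\[
-\log\EE[e^{-sT_n}]\ge k\bigl(\phi(K)-CK^{5/6}\bigr)-C\log(n/L).
\]
\end{prop}

\begin{proof}
We select $k$ subpaths of $\gamma[0,T_n]$. Let $W_0=B_{3L}$. For $1\le i\le k$, let $x_i$ be the last vertex of $\gamma[0,T_n]$ in $W_{i-1}$, and choose $z_i\in\lfloor r\rfloor\Z^2$ within distance $r$ of $x_i$. Let $\eta_i$ be the subpath from $x_i$ to the next exit from $B_{L-R}(z_i)$, and put $W_i=W_{i-1}\cup B_L(z_i)$.

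The vertex $x_{i+1}$ comes after $\eta_i$ and so lies in $B_L(z_i)$. Hence $|z_1|\le3L+r$ and $|z_{i+1}-z_i|\le L+r$. In particular $W_k\subset B_{n-2L}$, so the construction makes sense, and there are at most $(CK^2)^k$ possible sequences $(z_i)$. We have $\eta_i\in\mathcal P(z_i,W_{i-1})$ and $T_n\ge\sum_i|\eta_i|$. The $\eta_i$ are disjoint. Their tips lie in $B_{n-2L}\setminus B_{3L-1}$ and are at least $R-2>10\rho$ apart.

Condition on $\gamma[0,T_L]$, and put $\eta_0=\gamma[0,T_L-1]$ and $V=D\setminus\eta_0$. By the domain Markov property, the rest of $\gamma$ is the loop-erasure of a walk from $\gamma_{T_L}$ conditioned to leave $V$ in $D^c$. We apply Lemma \ref{cut}. The function $h$ is positive and harmonic on $B_n\setminus B_L$, so Harnack's inequality gives $\max_\Phi h/\min_\Phi h\le(n/L)^C$.

It remains to factorize the weight. With $V_i=D\setminus(\eta_0\cup\dots\cup\eta_{i-1})$,
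\[
w_V(\eta_1\cup\dots\cup\eta_k)=\prod_{i=1}^kw_{V_i}(\eta_i)\le\prod_{i=1}^ke^{CK^{2/3}}w_{B_{L-R/2}(z_i)}(\eta_i).
\]
Indeed, consider the loops in $V_i$ which meet $\eta_i$ and leave $B_{L-R/2}(z_i)$. Those contained in $B_{20L}(z_i)$ have mass at most $C(L/R)^2\le CK^{2/3}$, by Lemma \ref{loops}(1). The others have mass at most $C$, by Lemma \ref{loops}(2) with $F=\eta_{i-1}$. Now sum over the $\eta_i$ using Lemma \ref{onestep}, and then over $(z_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply the two propositions to $D=B_n$, with parameters $K$ and $K'$, and let $r$ and $n/r$ tend to infinity. For all large $K,K'$ we get
\[
\frac{\phi(K)-CK^{5/6}}{K+1}\le\frac{\phi(K')+\log(CK')}{K'}.
\]
So $\Gamma=\lim\phi(K)/K$ exists and is finite, and $\Gamma>0$ by \eqref{phi}. Since $M_D\ge T_n$, Proposition \ref{lowup} gives
\begin{equation}\label{laplow}
-\log\EE[e^{-sM_{D_n}}]\ge(\Gamma+o(1))\,ns^{4/5}\qquad\text{as }r\to\infty\text{ and }n/r\to\infty.
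\end{equation}
The same bound holds for $\widehat M_n$, by (B), and for the UST distance, which has the law of $M_D$ with $D=\Z^2\setminus\{x_n\}$.

If $D_n$ is simply connected and $\dist(0,D_n^c)\sim n$, then Proposition \ref{lowlow} gives equality in \eqref{laplow}. The other two cases need one preliminary step of Wilson's algorithm.

For $\widehat M_n$, by (B) we may consider $T_n$ in $B_{4n}$. First run a branch from a point at distance about $(1+\eps)n$ from $0$. It avoids $B_n$ with probability at least $c_\eps$, and then $T_n$ is at most the length of the new branch from $0$. Apply Proposition \ref{lowlow} to the remaining domain and let $\eps\to0$.

For the UST distance, root the tree at $x_n$ and first run a branch from a point at distance about $4r$ from $x_n$. By \cite[Theorem 1.6(b)]{BCK}, its length is at most $Cr^{5/4}$ with probability at least $1/2$. Apply Proposition \ref{lowlow} to its complement.

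Finally take $s=(4\Gamma n/(5m))^5$. The assumptions on $m$ say that $r\to\infty$ and $n/r\to\infty$. Put $v_n=\Gamma ns^{4/5}=5sm/4$. Markov's inequality and \eqref{laplow} give the inequality in the theorem, since $v_n-sm=bn^5m^{-4}$. In the cases of equality, apply (G) to $-s$ times the length, with $g(u)=-u^{4/5}$.
\end{proof}

\section{Lengths of order $n^2$ and $n$}\label{ends}

In these ranges we can afford a constant factor for each added vertex, and the arguments are simpler. It suffices to prove that the limits in Theorem \ref{T4} exist. The asymptotics of $I$ and $J$ then follow from Theorems \ref{T2} and \ref{T3}: given $\theta_j\to0$ or $v_j\to\infty$, apply those theorems along a sequence $n_j$ which grows fast enough.

\begin{proof}[Proof of Theorem \ref{T4}, part 1]
Fix $\eps$ and a large integer $L$, place $N$ boxes as in Section \ref{upper}, and let $t=L-10$. We now allow as $\eta_Q$ any set of disjoint self-avoiding paths with endpoints in $\{\|z\|=t\}$ and with all other vertices, at least one per path, in $\{\|z\|<t\}$. Such a set has at most $4L$ paths. Let $Z(m)$ be the sum of $\prod_Qw_Q(\eta_Q)$ over all choices with $\sum_Q|\eta_Q|\ge m$. We claim that, for large $n$,
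\begin{equation}\label{lattice}
e^{-CLN}Z(m)\le\PP\{M_{D_n}\ge m\}\le e^{CL^{3/2}N}Z\bigl(m-C(\eps+L^{-1})|D_n|\bigr).
\end{equation}

The subpaths of $\gamma$ of the above form are disjoint, because a point of norm $t$ has at most one neighbor of smaller norm. They account for all but $C(\eps+L^{-1})|D_n|$ steps of $\gamma$. The bound \eqref{orders} needs no separation of the tips, and its sum is at most $1$. By Lemma \ref{loops}(1), the ratio in \eqref{factor} is at most $\exp(CL^{3/2}N)$, since each loop counted there has diameter at least $\sqrt L$ or lies within $\sqrt L$ of the boundary of a box. This proves the upper bound.

For the lower bound, join the paths as in Steps 1 and 2 of Lemma \ref{join}, using deterministic lattice paths. Short arcs run along $\{\|z\|=t\}$ and long arcs along $\{\|z\|=t+1\}$. The two free tips are led to the entry and exit points through the remaining frame. As $|D_n|=O(n^2)$, the last link can reach $D_n^c$ in $O(n)$ steps. At most $CLN$ vertices are added, and each multiplies $w_{D_n}$ by at least $1/4$. The $\eta_Q$ can be read off from the resulting path. This proves \eqref{lattice}.

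By Cram\'er's theorem, $-(4L^2N)^{-1}\log Z(4L^2N\theta)$ converges, for $\theta<1-C/L$, to a convex nondecreasing function $I_L(\theta)$ which does not depend on $U$ or $\eps$. Filling the boxes with parallel segments shows that $I_L\le\log4$, and \eqref{lattice} shows that $I_L\ge-C/L$. So the $I_L$, for large $L$, are uniformly Lipschitz near each $\theta\in(0,1)$. By \eqref{lattice}, all limit points of $-|D_n|^{-1}\log\PP\{M_{D_n}\ge\theta|D_n|\}$ lie within $C_\theta(\eps+L^{-1/2})$ of $I_L(\theta)$. Let $\eps\to0$ and $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}, part 2]
Let $u(x,m)$ be the infimum of $\PP\{M_D\le m\}$ over finite sets $D$ not containing $x$, where $M_D=0$ if $0\notin D$. Running Wilson's algorithm from $x$ and then from $0$ shows that
\begin{equation}\label{super}
u(x+y,m+m')\ge u(x,m)\,u(y,m').
\end{equation}

Let $R=n^{2/3}$ and consider the LERW $\gamma$ in $B_n$. By Lemmas \ref{loops} and \ref{small}, there is $x\notin B_n$ such that the event $\{M_n\le m,\ S(\sigma_{B_n})=x\}\cap\cN(B_n,R)$ has probability at least $e^{-CR}\PP\{M_n\le m\}$. Suppose that $0\in D$ and $x\notin D$. On this event there is a time $t<\sigma_D$ with
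\[
|\LE(S[0,t])|\le m\qquad\text{and}\qquad\dist(S_t,D^c)\le R+1.
\]
Indeed, let $\gamma_j$ be the first vertex within distance $R+1$ of $D^c$, and take $t=0$ if $j=0$ and $t=\tau_j$ otherwise. From the first such time, the walk follows a shortest path to $D^c$ with probability at least $4^{-CR}$. Hence $u(x,m+CR)\ge e^{-CR}\PP\{M_n\le m\}$.

If $k=\lceil n'/n\rceil$, then $kx\notin B_{n'}$, and \eqref{super} gives
\[
\PP\{M_{n'}\le k(vn+Cn^{2/3})\}\ge\bigl(e^{-Cn^{2/3}}\PP\{M_n\le vn\}\bigr)^k.
\]
Let $J(v)$ and $\overline J(v)$ be the lower and upper limits of $-n^{-1}\log\PP\{M_n\le vn\}$. They are nonincreasing, and a straight path shows that they are at most $\log4$ for $v>1$. Letting $n'\to\infty$, and then $n\to\infty$ along a suitable sequence, we get $\overline J(v')\le J(v)$ for $v'>v>1$. Thus $\overline J=J$ at every continuity point of $J$.
\end{proof}

\end{document}
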